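\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Fp{{\mathbb{F}_p}}
\newcommand\Zp{{\mathbb{Z}_p}}
\newcommand\Qp{{\mathbb{Q}_p}}
\newcommand\T{\mathbf{T}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cX{\mathcal{X}}
\newcommand\CNL{\mathcal{CNL}_{\cO}}
\newcommand\gm{\mathfrak{m}}
\newcommand\lie{\mathfrak{g}}
\newcommand\HH{\mathrm{H}}
\newcommand\ord{\mathrm{ord}}
\newcommand\ur{\mathrm{ur}}
\newcommand\cyc{\mathrm{cyc}}
\newcommand\lsem{\llbracket}
\newcommand\rsem{\rrbracket}
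\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem*{assumption*}{Assumption}

\title{On singular components of the eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33, 11F80, 11F85.}
\keywords{Eigencurve, Hida families, weight one forms, Galois deformations, Selmer groups}

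\begin{document}

\begin{abstract}
We prove that an irreducible component of the eigencurve can be singular. For every prime $p\geq5$, we construct geometrically irreducible ordinary components with arbitrarily many singular points, at which the Galois representation of the component has no ordinary filtration. These points are classical of weight $1$. It follows that the number of classical weight $1$ forms in a Hida family without complex multiplication is unbounded, even when $p$ and the residual representation are fixed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The ordinary eigencurve at classical points}
Let $p\geq5$ be a prime, let $N$ be a positive integer prime to $p$, and let $\T(N)$ be Hida's ordinary cuspidal Hecke algebra of tame level $N$. It is finite and flat over $\Lambda=\Zp\lsem X\rsem$. Its rigid generic fiber $\cC^\ord(N)$ is an open and closed subspace of the cuspidal eigencurve \cite{CM,Buz}, and the irreducible components of $\cC^\ord(N)$ correspond to Galois conjugacy classes of Hida families. We always give a component its reduced structure.

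A weight $1$ newform of level $N$ is called \emph{$p$-regular} if its Hecke polynomial at $p$ has distinct roots, and \emph{$p$-irregular} otherwise. The background to this paper is the following set of results, from \cite{Hida}, \cite{BeDi} and \cite{GV}.

\begin{theorem}[Hida, Bella\"iche--Dimitrov, Ghate--Vatsal]\label{thm:known}\
\begin{enumerate}
\item $\cC^\ord(N)$ is smooth at every classical point of weight $k\geq2$ which is new at $N$.
\item $\cC^\ord(N)$ is smooth at both $p$-stabilizations of a $p$-regular weight $1$ newform of level $N$.
\item An irreducible component of $\cC^\ord(N)$ without complex multiplication contains only finitely many classical points of weight $1$.
\end{enumerate}
\end{theorem}

\subsection{The irregular weight $1$ setting}
Smoothness can fail at $p$-irregular forms. Dimitrov and Ghate \cite{DG} observed that such a form may lie on several irreducible components. For forms with complex multiplication by a field in which $p$ splits, Betina and Dimitrov \cite[Theorem B]{BD1} computed the completed local ring of the eigencurve, and found three or four analytic branches. For the other $p$-irregular forms, Betina, Maksoud and Pozzi \cite[Theorem A]{BMP} found four smooth branches, assuming that certain $p$-adic regulators do not vanish.

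The completed local ring does not say how these branches are distributed among the global components. In particular, it leaves open whether each component is itself smooth. In the introduction of \cite{BD2}, Betina and Dimitrov accordingly distinguish two possibilities for a Hida family through a $p$-irregular point. Either its local ring is a discrete valuation ring, or it is not normal, and then its Galois representation might have no ordinary filtration. To our knowledge, the second possibility has not been shown to occur. We prove that it does, in the following setting.

\begin{assumption*}
$K$ is an imaginary quadratic field in which $p$ splits, with class number $h_K$ prime to $p$. The character $\bar\psi\colon G_K\to\mathbb{F}_p^\times$ is trivial on the decomposition groups at both primes above $p$, and $\varphi=\bar\psi/\bar\psi^\tau$ satisfies $\varphi^2\neq1$. Here $\tau$ denotes complex conjugation.
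\end{assumption*}

Such a pair $(K,\bar\psi)$ exists for every $p\geq5$. One may take $K=\Q(\sqrt{1-p})$, since counting reduced forms gives $h_K\leq\frac23(p-1)+\sqrt{(p-1)/3}<p$. The Grunwald--Wang theorem then provides $\bar\psi$, by prescribing it above $p$ and above one other odd split prime. We put $\bar\rho=\Ind_K^\Q\bar\psi$.

\subsection{Singular components}
An \emph{ordinary filtration} of a representation $G_\Q\to\GL_2(A)$ over a local ring $A$ is a rank $1$ direct summand of $A^2$ which is stable under the decomposition group at $p$ and has unramified quotient.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Let $(K,\bar\psi)$ be as above and let $n\geq1$. There exist a tame level $N$, a finite extension $E/\Qp$, and a geometrically irreducible component $Z$ of $\cC^\ord(N)_E$, with residual representation $\bar\rho$ and without complex multiplication, which contains at least $n$ points $x$ such that:
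\begin{enumerate}
\item $x$ is the $p$-stabilization of a $p$-irregular weight $1$ newform of level $N$;
\item the Galois representation over $\widehat{\cO}_{Z,x}$ has no ordinary filtration;
\item $Z$ is singular at $x$.
\end{enumerate}
\end{theorem}

In particular, $\T(N)$ has a minimal prime $\mathfrak{a}$ such that $(\T(N)/\mathfrak{a})[1/p]$ is not normal. Since $Z$ is geometrically irreducible, its singular points are not intersections of conjugate components. The theorem uses no hypothesis from transcendence theory. The level $N$ comes from Chebotarev's theorem and is not explicit; we say nothing about tame level $1$.

\subsection{Weight $1$ forms in non-CM families}
Dimitrov and Ghate \cite{DG} made Theorem \ref{thm:known}(3) quantitative, with bounds that depend on invariants of the family; see also \cite{Stu} for a different proof of finiteness. Theorem \ref{thm:intro} shows that some such dependence is necessary.

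\begin{corollary}
For every $p\geq5$, the number of classical weight $1$ points on a geometrically irreducible non-CM component of $\cC^\ord(N)$ is unbounded as $N$ varies. This remains true if the residual representation is required to be $\bar\rho$.
\end{corollary}

\subsection{Overview of the proof}

\subsubsection{Joining two branches}
Near a $p$-irregular point induced from $K$, there is a deformation parameter $s$ in the dihedral direction and a parameter $u$ transverse to it. We arrange for the non-CM ordinary locus to have an equation of the form
\[u^2=s^2(s-s_1)\cdot(\text{unit}),\qquad |s_1|<1,\]
on an open unit bidisc. The ramification at $s=s_1$ then connects the branches through the origin. This amounts to prescribing the restriction at $p$ of a Selmer class modulo $p$, and to a non-vanishing condition on its derivative in $s$.

\subsubsection{Deforming in a congruence subgroup}
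The auxiliary primes in Ramakrishna's lifting method \cite{Ram} are of Steinberg type, which excludes classical weight $1$ points. We use instead primes at which $\bar\rho$ is trivial and inertia acts with eigenvalues $\zeta^{\pm1}$, for a root of unity $\zeta$ of $p$-power order. This local type appears in work of Taylor \cite{Tay}. Trivial primes were introduced in lifting problems by Hamblen--Ramakrishna \cite{HR}, and are central to the relative deformation theory of Fakhruddin--Khare--Patrikis \cite{FKP}. Our local condition becomes formally smooth when $\SL_2$ is replaced by its congruence subgroup of level $\zeta-1$, viewed as a smooth group scheme. Its tangent space is then a transverse condition in the sense of Mazur--Rubin \cite{MR}, and such conditions suffice to move the Selmer class to any position.

\subsubsection{Multiplying the singular points}
We add $r$ further primes at which inertia has order $p$. The resulting curve is a small perturbation of the cover obtained by adjoining a Frobenius eigenvalue at each of these primes. We show that a connected component of this cover has degree at least $2^{r-1}$, and that each of its sheets carries a singular weight $1$ point. Known cases of the Fontaine--Mazur conjecture then map the curve to $\cC^\ord(N)$.

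\subsection*{Notation}
Let $\varepsilon_K$ be the quadratic character of $K$, and $\chi_\cyc$ the $p$-adic cyclotomic character. For a character $\psi$ of $G_K$, we write $\Ind\psi$ in the basis where $G_K$ acts by $\diag(\psi,\psi^\tau)$ and $\tau$ by $(\begin{smallmatrix}0&1\\1&0\end{smallmatrix})$. Let $\psi_0$ be the Teichm\"uller lift of $\bar\psi$, and $\rho_0=\Ind\psi_0$. Let $F$ be the compositum of $\Q(\mu_p)$ and the field cut out by $\rho_0$, and let $\Sigma_0\ni p$ be the set of primes ramified in $F$. The group $\Delta=\Gal(F/\Q)$ has order prime to $p$. A prime is \emph{trivial} if it splits completely in $F$.

Put $H=(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix})$, $e_+=(\begin{smallmatrix}0&1\\0&0\end{smallmatrix})$ and $e_-=(\begin{smallmatrix}0&0\\1&0\end{smallmatrix})$. The adjoint module of $\bar\rho$ is
\[\lie=\mathfrak{sl}_2(\Fp)=\Fp H\oplus V,\qquad \Fp H\simeq\Fp(\varepsilon_K),\qquad V=\Fp e_+\oplus\Fp e_-\simeq\Ind\varphi.\]
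The module $V$ is absolutely irreducible, and self-dual for the form $(x,y)=\tr(xy)$.

For a prime $q$, let $I_q\subset D_q\subset G_\Q$ be inertia and decomposition groups. If $q\neq p$, let $\phi_q\in D_q$ be an arithmetic Frobenius element, and let $t_q\in I_q$ generate the maximal pro-$p$ quotient of $I_q$. Fix a generator of $\mu_p$. When $q$ is trivial, we normalize $t_q$ so that the local Tate pairing of $c\in\HH^1(\Q_q,V)$ with an unramified class $y\in\HH^1(\Q_q,V(1))$ is $\langle c,y\rangle_q=(c(t_q),y(\phi_q))$. For a finite set of primes $\Sigma\supseteq\Sigma_0$, we write $\HH^i_\Sigma$ for the cohomology of the Galois group $G_\Sigma$ of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$.

A continuous homomorphism $\nu$ from $G_K$ to an abelian pro-$p$ group is \emph{anticyclotomic} if $\nu^\tau=\nu^{-1}$. Fix $\gamma\in I_p$ with $\chi_\cyc(\gamma)=1+p$. As $p\nmid h_K$, there is a unique anticyclotomic $\alpha\colon G_K\to\Zp$ with $\alpha(\gamma)=1$; it is unramified outside $p$. Fix a Frobenius element $\phi\in D_p$ with $\alpha(\phi)=0$. Then $\gamma$ and $\phi$ generate the maximal pro-$p$ quotient of $D_p$, and $\gamma$ generates the inertia subgroup of the abelianization of this quotient.

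\tableofcontents

\section{Selmer groups and auxiliary primes}

\subsection{Two existence lemmas}
Let $\Sigma\supseteq\Sigma_0$ be a finite set of primes.

\begin{lemma}\label{lem:cheb}
There are infinitely many trivial primes $q\notin\Sigma$, with a choice of $D_q$, for which all of the following data take arbitrarily prescribed values:
\begin{enumerate}
\item the linear maps $\HH^1_\Sigma(M)\to M$, $c\mapsto c(\phi_q)$, for $M=V$, $V(1)$ and $\Fp(\varepsilon_K)(1)$;
\item the image of $\phi_q$ under a given anticyclotomic surjection from $G_K$ onto a finite abelian $p$-group, unramified outside $\Sigma$;
\item the class of $q\in1+p\Zp$ modulo a given power of $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cX$ be the Galois group of the maximal abelian pro-$p$ extension of $F$ unramified outside $\Sigma$. As $p\nmid\#\Delta$, it is the direct sum of its $\Delta$-isotypic components. For $M$ as in (1), we have $\HH^1_\Sigma(M)=\Hom_\Delta(\cX,M)$. Since $M$ is absolutely irreducible, the evaluation map $\cX\to\Hom(\HH^1_\Sigma(M),M)$ is surjective, and it factors through the $M$-component. The data (2) and (3) are given by quotients of the $\varepsilon_K$-component and of the trivial component. These five components are distinct, because $V$ and $\varepsilon_K$ are unramified at $p$. Chebotarev's theorem gives the result.
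\end{proof}

The next statement is a form of Poitou--Tate duality; see \cite[Theorem 2.3.4]{MR}.

\begin{lemma}\label{lem:PT}
Let $M$ be a finite $G_\Sigma$-module of $p$-power order, and let $\Sigma'$ be a finite set of primes disjoint from $\Sigma$. Let $c_v\in\HH^1(\Q_v,M)$ for $v\in\Sigma$, and $c_v\in\HH^1(\Q_v,M)/\HH^1_\ur(\Q_v,M)$ for $v\in\Sigma'$. These classes come from $\HH^1_{\Sigma\cup\Sigma'}(M)$ if and only if $\sum_v\langle c_v,y\rangle_v=0$ for all $y\in\HH^1_\Sigma(M^\vee(1))$.
\end{lemma}

\subsection{Prescribing a Selmer class at $p$}

\begin{definition}
A \emph{marked set} is a finite set $Q$ of trivial primes, with an element $\kappa_q\in\Fp$ for each $q\in Q$. Its Selmer group $\Sel_Q$ consists of the classes $z\in\HH^1(\Q,V)$ which are unramified outside $Q\cup\{p\}$ and satisfy
\[z(\phi_q)=\kappa_q\,z(t_q)\qquad(q\in Q).\]
We denote by $\Sel_Q^*\subseteq\HH^1(\Q,V(1))$ the dual Selmer group.
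\end{definition}

The local condition at $q\in Q$ is a plane complementary to $\HH^1_\ur(\Q_q,V)$. In the Greenberg--Wiles formula, the place $p$ contributes $4-2$, the infinite place contributes $-1$, and all other places contribute $0$. Hence
\begin{equation}\label{eq:GW}
\dim\Sel_Q=\dim\Sel_Q^*+1.
\end{equation}

\begin{proposition}\label{prop:selmer}
For every $m\geq1$, there is a nonempty marked set $Q$ of primes congruent to $1$ modulo $p^m$ with the following properties.
\begin{enumerate}
\item $\Sel_Q^*=0$, and $\Sel_Q$ is spanned by a class $z$ with $z(\gamma)=e_-$ and $z(\phi)=e_+$.
\item If $\dot z\in\HH^1(\Q,V)$ is unramified outside $Q\cup\{p\}$ and satisfies
\begin{equation}\label{eq:zdot}
\dot z(\phi_q)=\kappa_q\,\dot z(t_q)+\alpha(\phi_q)\,z(t_q)\qquad(q\in Q),
\end{equation}
then $\dot z(\phi)\notin\Fp e_+$.
\end{enumerate}
\end{proposition}
\begin{proof}
All primes below are chosen by Lemma \ref{lem:cheb} and are congruent to $1$ modulo $p^m$. We require $\alpha(\phi_q)\equiv0\pmod p$ for all of them, except for the prime called $q_0$, for which we require $\alpha(\phi_{q_0})\equiv1\pmod p$.

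We first find a marked set with trivial dual Selmer group. If $\Sel^*_Q\neq0$, then $\dim\Sel_Q\geq2$ by \eqref{eq:GW}. Choose $q$ so that evaluation at $\phi_q$ maps $\Sel_Q$ onto $V$ and is nonzero on $\Sel^*_Q$, and mark $q$ arbitrarily. Let $y\in\Sel^*_{Q\cup\{q\}}$. By global reciprocity, its restriction at $q$ is orthogonal to the image of $\Sel_Q$, which is $\HH^1_\ur(\Q_q,V)$. It is also orthogonal to the new local condition, so it vanishes. Thus $\Sel^*_{Q\cup\{q\}}\subsetneq\Sel^*_Q$. Starting from the empty set, we reach a marked set $Q_0$ such that $\Sel_{Q_0}$ is a line $\Fp z^\circ$.

We next add classes with prescribed local components, as in \cite{KLR}. Identify $W=\HH^1(\Qp,V)$ with $V^2$ by $c\mapsto(c(\gamma),c(\phi))$. Put $w_0=(0,e_-)$, and let $w_1,\dots,w_{4(p-1)}$ list each vector of a basis of $W$ exactly $p-1$ times. We construct by induction on $i$ a prime $q_i$ and a linear map $x\mapsto z_{i,x}$ from $V$ to $\HH^1(\Q,V)$. Let $\Sigma^{(i)}=\Sigma_0\cup Q_0\cup\{q_j:j<i\}$, and choose $q_i$ such that
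\[z^\circ(\phi_{q_i})=e_+,\qquad z_{j,x}(\phi_{q_i})=0\ \ (j<i),\qquad y(\phi_{q_i})=-\langle w_i,y\rangle_p\,e_-\ \ \bigl(y\in\HH^1_{\Sigma^{(i)}}(V(1))\bigr).\]
By Lemma \ref{lem:PT}, for each $x\in V$ there is a class $z_{i,x}$, unramified outside $\Sigma^{(i)}\cup\{q_i\}$ and locally trivial on $\Sigma^{(i)}\setminus\{p\}$, such that
\[z_{i,x}(t_{q_i})=x,\qquad z_{i,x}|_{D_p}=(x,e_-)\,w_i.\]
We take it linear in $x$. The ramification of these classes shows that $z^\circ$ and the $z_{j,e_\pm}$ are linearly independent, so the conditions imposed on the next prime are consistent. By construction, $z_{i,x}$ vanishes on $D_q$ for $q\in Q_0$ and for $q=q_j$ with $j\neq i$.

Define an endomorphism $L_i$ of $V$ by $L_ix=z_{i,x}(\phi_{q_i})$; we have no control over it. The polynomials
\[\det(\kappa-L_i),\qquad(\adj(\kappa-L_i)e_+,e_-),\qquad(\adj(\kappa-L_i)^2e_+,e_-)\]
are monic in $\kappa$, of degrees $2$, $1$ and $2$. Since $p\geq5$, we can mark $q_i$ by some $\kappa_i\in\Fp$ such that $\kappa_i-L_i$ is invertible and such that, with $x_i=(\kappa_i-L_i)^{-1}e_+$,
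\begin{equation}\label{eq:marks}
((\kappa_0-L_0)^{-1}x_0,e_-)\neq0,\qquad (x_i,e_-)\neq0\quad(i\geq1).
\end{equation}

Let $J$ be a set of indices containing $0$, and put $Q=Q_0\cup\{q_i:i\in J\}$. If $c\in\Sel_Q$, then $c-\sum_{i\in J}z_{i,c(t_{q_i})}$ lies in $\Sel_{Q_0}$, so it equals $\lambda z^\circ$ for some $\lambda\in\Fp$. The condition at $q_i$ then reads $c(t_{q_i})=\lambda x_i$. Hence $\Sel_Q$ is the line spanned by
\[z=z^\circ+\sum_{i\in J}z_{i,x_i},\qquad\text{and}\qquad z|_{D_p}=z^\circ|_{D_p}+\sum_{i\in J}(x_i,e_-)\,w_i.\]
The subset sums of $p-1$ nonzero elements of $\Fp$ cover $\Fp$, since each new element enlarges the set of sums until it is everything. So we can choose $J$ with $z|_{D_p}=(e_-,e_+)$. Together with \eqref{eq:GW}, this proves (1).

For (2), put $\dot x=-(\kappa_0-L_0)^{-1}x_0$. The class $z_{0,\dot x}$ satisfies \eqref{eq:zdot}, so any solution $\dot z$ differs from it by a multiple of $z$. Therefore $\dot z(\phi)\in(\dot x,e_-)e_-+\Fp e_+$, and $(\dot x,e_-)\neq0$ by \eqref{eq:marks}.
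\end{proof}

\subsection{Anticyclotomic characters}\label{sec:characters}
For the rest of the paper, fix an integer $r\geq1$, put $m=r+3$, and take $Q$ and $z$ as in Proposition \ref{prop:selmer}. We now realize the marks by a global character.

\begin{lemma}\label{lem:chi}
There exist a finite set of primes $Q'$, disjoint from $\Sigma_0\cup Q$, and an anticyclotomic $\chi\colon G_K\to\Z/p^m$, unramified outside $Q\cup Q'$ and trivial on $D_p$, such that:
\begin{enumerate}
\item for $q\in Q$, we have $\chi(t_q)=1$ and $\chi(\phi_q)\equiv\kappa_q\pmod p$;
\item every $q\in Q'$ splits completely in $K(\mu_{p^m})$ and satisfies $\varphi(\phi_q)\neq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $M=(\Z/p^m)(\varepsilon_K)$, $\Sigma=\Sigma_0\cup Q$ and $K'=K(\mu_{p^m})$. Anticyclotomic homomorphisms to $\Z/p^m$ are the same as classes in $\HH^1(\Q,M)$. The local classes in (1) exist because $p^m\mid q-1$, and we prescribe the zero class on $\Sigma_0$. By Lemma \ref{lem:PT} and local duality, it suffices to find $Q'$ satisfying (2) such that $\HH^1_\Sigma(M^\vee(1))$ injects into $\bigoplus_{q\in Q'}\HH^1_\ur(\Q_q,M^\vee(1))$.

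A central element of $\Gal(K'/\Q)$ acts by $-1$ on $M^\vee(1)$. Hence a nonzero class $y\in\HH^1_\Sigma(M^\vee(1))$ restricts to a nonzero homomorphism on $G_{K'}$. The character $\varphi$ is unramified above $p$, so it is also nontrivial on $G_{K'}$. As a group is not the union of two proper subgroups, some $g\in G_{K'}$ has $y(g)\neq0$ and $\varphi(g)\neq1$. Chebotarev's theorem gives a prime satisfying (2) at which $y$ is nonzero. We take one such prime for each $y$.
\end{proof}

The map $(\chi,\alpha)\colon G_K\to\Z/p^m\times\Fp$ is surjective, as one sees by evaluating at $t_q$ for $q\in Q$ and at $\gamma$. Using Lemma \ref{lem:cheb}, we choose distinct trivial primes $\ell_1,\dots,\ell_r$ outside $\Sigma_0\cup Q\cup Q'$ such that, writing $\phi_j=\phi_{\ell_j}$ and $t_j=t_{\ell_j}$,
\begin{equation}\label{eq:ell}
\ell_j\not\equiv1\ (\mathrm{mod}\ p^2),\qquad z(\phi_j)=e_+-e_-,\qquad\chi(\phi_j)=p^j,\qquad\alpha(\phi_j)\equiv1\ (\mathrm{mod}\ p),
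\end{equation}
and such that every class in $\HH^1_{\Sigma_0}(\Fp(\varepsilon_K)(1))$ vanishes at $\phi_j$. By Lemma \ref{lem:PT}, the last condition gives an anticyclotomic $\chi_j\colon G_K\to\Fp$ which is trivial on $D_p$, unramified outside $\ell_j$, and satisfies $\chi_j(t_j)=1$.

\begin{lemma}\label{lem:nu}
Let $\nu$ be an anticyclotomic homomorphism unramified outside $p\ell_1\cdots\ell_r$. Then $\nu(t_j)^p=1$ and $\nu=\nu(\gamma)^{\alpha}\prod_j\nu(t_j)^{\chi_j}$. In particular, $\nu(\phi)=1$.
\end{lemma}
\begin{proof}
We have $\nu(t_j)^{\ell_j-1}=1$ and $p^2\nmid\ell_j-1$, which gives the first claim. The quotient of the two sides of the formula is everywhere unramified, hence trivial because $p\nmid h_K$.
\end{proof}

\section{Deformations in a congruence subgroup}

\subsection{The congruence group scheme}
Let $\zeta$ be a primitive $p^m$-th root of unity, and put $\cO=\Zp[\zeta]$, $\pi=\zeta-1$ and $\zeta_p=\zeta^{p^{m-1}}$. Let $\CNL$ be the category of complete noetherian local $\cO$-algebras with residue field $\Fp$. For $A\in\CNL$, define
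\[\cG(A)=\{M\in M_2(A):\tr M+\pi\det M=0\},\qquad M*M'=M+M'+\pi MM'.\]
This is a group with identity $0$ and inversion $M\mapsto\adj M$. The map $M\mapsto1+\pi M$ is a homomorphism to $\SL_2(A)$, injective when $A$ is $\cO$-flat. Write
\[M^0=M-\tfrac12\tr M,\qquad d(M)=-\det M^0.\]
By Hensel's lemma, $M\mapsto M^0$ is a bijection $\cG(A)\to\mathfrak{sl}_2(A)$. Two elements $M,M'$ commute if the matrices $M^0,M'^0$ do. If $\pi A=0$, then $\cG(A)$ is the additive group $\mathfrak{sl}_2(A)$. If $A'\to A$ is a surjection whose kernel $I$ is killed by $\gm_{A'}$, then $\cG(A')$ is a central extension of $\cG(A)$ by $\lie\otimes I$, and $M*M'=M+M'$ for $M'\in\lie\otimes I$. In particular, $\cG(A)$ is a pro-$p$ group.

For a power $\zeta'$ of $\zeta$, put $[\zeta']=(\zeta'-\zeta'^{-1})/2\pi\in\cO$. Then $[\zeta]\equiv1\pmod\pi$, and $[\zeta^{p^j}]$ has $\pi$-adic valuation $p^j-1$ for $0\leq j<m$. We set $\xi=[\zeta_p]$.

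\begin{lemma}\label{lem:order}
Let $\zeta'\neq1$ be a power of $\zeta$. If $M\in\cG(A)$ satisfies $d(M)=[\zeta']^2$, then the order of $M$ divides that of $\zeta'$.
\end{lemma}
\begin{proof}
It suffices to treat the universal such $M$ with given reduction modulo $\gm_A$. Then $A$ is the quotient of a power series ring over $\cO$ by one equation which is nonzero modulo $\pi$, so $A$ is $\cO$-flat. The matrix $g=1+\pi M$ has determinant $1$, and
\[(\tr g)^2=4+4\pi^2d(M)=(\zeta'+\zeta'^{-1})^2.\]
As $\tr g\equiv2\pmod{\gm_A}$, the characteristic polynomial of $g$ has the distinct roots $\zeta'^{\pm1}$. We conclude by the Cayley--Hamilton theorem.
\end{proof}

\subsection{The deformation ring}
Put $S=\{p\}\cup Q\cup Q'\cup\{\ell_1,\dots,\ell_r\}$ and $\Sigma=S\cup\Sigma_0$. Let $\Pi$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $F$ unramified outside $S$. It is topologically finitely generated. By the Schur--Zassenhaus theorem, we may identify $\Delta$ with a subgroup of $\Pi$ containing $\tau$. For $q\in Q'$, we conjugate $D_q$ by an element of $G_F$ so that the prime-to-$p$ part of the image of $\phi_q$ in $\Pi$ lies in $\Delta$.

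Let $\Pi$ act on $\cG(A)$ by conjugation through $\rho_0$. A continuous cocycle $c\colon\Pi\to\cG(A)$ defines a representation $(1+\pi c)\rho_0$. The identity
\[\Ind(\psi_0\zeta^\chi)=(1+\pi c_1)\rho_0\]
defines a cocycle $c_1\colon\Pi\to\cG(\cO)$. It is diagonal, vanishes on $\Delta$ and on $D_p$, and is congruent to $\chi H$ modulo $\pi$ on $G_K$.

\begin{definition}
For $A\in\CNL$, let $\cD(A)$ be the set of pairs $(c,\mu)$, where $\mu\in\gm_A^{\oplus r}$ and $c\colon\Pi\to\cG(A)$ is a continuous cocycle, vanishing on $\Delta$ and congruent to $c_1$ modulo $\gm_A$, such that:
\begin{enumerate}[label=(D\arabic*)]
\item for $q\in Q$, we have $d(c(t_q))=[\zeta]^2$ and $c(\phi_q)^0\in A\cdot c(t_q)^0$;
\item for $q\in Q'$, we have $c(t_q)=c_1(t_q)$;
\item for $1\leq j\leq r$, we have $c(t_j)^0=\mu_j\,c(\phi_j)^0$ and $\mu_j^2\,d(c(\phi_j))=\xi^2$.
\end{enumerate}
\end{definition}

For $q\in Q$, we have $c(t_q)^0\equiv H\pmod{\gm_A}$, so the factor of proportionality in (D1) is the ratio of the upper-left entries. All the conditions are therefore closed, and $\cD$ is represented by a ring $R\in\CNL$. From now on $(c,\mu)$ denotes the universal pair. Let $s,u\in\gm_R$ be the upper-left and lower-left entries of $c(\gamma)^0$.

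For $v\in\Sigma$, define $\cN_v\subseteq\HH^1(\Q_v,\lie)$ as follows. It is the whole group if $v=p$. If $v=q\in Q$, it consists of the homomorphisms $y$ with $y(t_q)\in V$ and $y(\phi_q)-\kappa_qy(t_q)\in\Fp H$. Otherwise, it is the unramified subgroup. Writing out (D1)--(D3) over the dual numbers shows that the tangent space of $\cD$ is $\Sel_\cN\oplus\mathbb{F}_p^r$, where $\Sel_\cN$ is the Selmer group of these local conditions. By Proposition \ref{prop:selmer}(1) and the assumption $p\nmid h_K$,
\[\Sel_\cN=\Fp\,\alpha H\oplus\Fp\,z.\]
The dual Selmer group vanishes. For the summand $V$ this is Proposition \ref{prop:selmer}(1). For the summand $\Fp H$ it follows from the Greenberg--Wiles formula, in which $p$ contributes $1$ and all other places contribute $0$. Since $\alpha(\gamma)=1$ and $z(\gamma)=e_-$, we obtain a surjection
\[\cP=\cO\lsem s,u,\mu_1,\dots,\mu_r\rsem\twoheadrightarrow R\]
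which is an isomorphism on tangent spaces.

The involution $(c,\mu)\mapsto(HcH,\mu)$ of $\cD$ induces an involution of $R$, compatible with the involution $u\mapsto-u$ of $\cP$. Diagonal entries of $c$ are even and off-diagonal entries are odd. So they lift to $\cP^+=\cO\lsem s,u^2,\mu\rsem$ and to $u\cP^+$ respectively. Choose $y_j,y_j^+,y_j^-\in\cP^+$ such that
\[c(\phi_j)^0=\begin{pmatrix}y_j&uy_j^+\\uy_j^-&-y_j\end{pmatrix},\qquad\text{and put}\qquad d_j=y_j^2+u^2y_j^+y_j^-\in\cP^+.\]
The next result is an instance of B\"ockle's local-to-global principle \cite{Boc}.

\begin{proposition}\label{prop:presentation}
We have $R=\cP/(\mu_1^2d_1-\xi^2,\dots,\mu_r^2d_r-\xi^2)$.
\end{proposition}
\begin{proof}
Let $J=\ker(\cP\to R)$, and let $J_0\subseteq J$ be the ideal in the statement. Put $A=\cP/(J_0+\gm_\cP J)$ and $I=\ker(A\to R)$. We claim that the universal pair lifts to $\cD(A)$. This gives a section $R\to A$, which is surjective because $A\to R$ is an isomorphism on tangent spaces. Then $I=0$, and $J=J_0$ by Nakayama's lemma.

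We first lift $c|_{D_v}$ to a cocycle $c_v\colon D_v\to\cG(A)$ for each $v\in\Sigma$.
\begin{itemize}
\item For $v=p$, a lift exists because $\HH^2(\Qp,\lie)=0$.
\item For $v\in\Sigma_0\setminus\{p\}$, the group $D_v/(I_v\cap G_F)$ has $p$-cohomological dimension $1$. So there is a lift vanishing on $I_v\cap G_F$.
\item For $v=q\in Q$, lift the off-diagonal entries of $c(t_q)^0$ arbitrarily, and solve $d=[\zeta]^2$ for the diagonal entry, which is a unit. Lift also the factor of proportionality in (D1). This gives commuting lifts of $c(t_q)$ and $c(\phi_q)$. The first has order dividing $p^m$ by Lemma \ref{lem:order}, and $p^m\mid q-1$. So they define a homomorphism $c_q$ satisfying (D1).
\item For $v=q\in Q'$, let $g\in\Delta$ be the prime-to-$p$ part of $\phi_q$. It is central in the image of $D_q$ in $\Pi$, because $q\equiv1\pmod p$. As $c(g)=0$, it fixes $c(D_q)$ pointwise. Since $\varphi(g)\neq1$, the restriction $c|_{D_q}$ is a homomorphism into the diagonal subgroup. It is the product of $c_1$ and an unramified homomorphism, and we lift the latter.
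\item For $v=\ell_j$, lift $c(\phi_j)^0$ by means of $y_j,y_j^\pm$, and lift $c(t_j)^0$ to $\mu_j$ times this matrix. The relation $\mu_j^2d_j=\xi^2$ holds in $A$, so the lift of $c(t_j)$ has order dividing $p$ by Lemma \ref{lem:order}. We obtain a homomorphism satisfying (D3).
\end{itemize}

The dual Selmer group vanishes. By Poitou--Tate duality, $\HH^2_\Sigma(\lie)$ injects into $\bigoplus_{v\in\Sigma}\HH^2(\Q_v,\lie)$, and $\HH^1_\Sigma(\lie)$ surjects onto $\bigoplus_{v\in\Sigma}\HH^1(\Q_v,\lie)/\cN_v$. So $c$ lifts to a cocycle $c'\colon G_\Sigma\to\cG(A)$ such that the class of $c'|_{D_v}-c_v$ lies in $\cN_v\otimes I$ for every $v\in\Sigma$.

Adding a cocycle with class in $\cN_v\otimes I$ preserves the properties of $c_v$ listed above. For $q\in Q$, this follows from $c_q(t_q)^0\equiv H$ and $c_q(\phi_q)^0\equiv\kappa_qH$ modulo $\gm_A$. For the other $v\neq p$, such a cocycle vanishes on $I_v\cap G_F$, and we have $\mu_jI=0$. Hence $c'$ factors through $\Pi$ and satisfies (D1)--(D3). Finally, $\HH^1(\Delta,\lie)=0$, so after changing $c'$ by a coboundary with values in $\lie\otimes I$, it vanishes on $\Delta$. This proves the claim.
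\end{proof}

\subsection{The universal cocycle at $p$ and at the primes $\ell_j$}

\begin{proposition}\label{prop:shape}\
\begin{enumerate}
\item Over $R/(u)$, the cocycle $c$ is diagonal. On $G_K$ it equals $c_1*\nu$, with $\nu$ anticyclotomic and unramified outside $p\ell_1\cdots\ell_r$.
\item There are $a,b_0,b_+,b_-\in\cP^+$ such that
\[c(\gamma)^0=\begin{pmatrix}s&ua\\u&-s\end{pmatrix},\qquad c(\phi)^0=u\begin{pmatrix}ub_0&b_+\\b_-&-ub_0\end{pmatrix}.\]
\item Modulo $\gm_\cP$, we have
\[b_+\equiv1,\qquad b_-\equiv0,\qquad\frac{\partial b_-}{\partial s}\not\equiv0,\qquad\frac{\partial y_j}{\partial s}\equiv1,\qquad y_j^\pm\equiv\pm1.\]
\item The constant term $\beta_j\in\cO$ of $y_j$ has $\pi$-adic valuation $p^j-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Odd elements vanish in $R/(u)$, so $c$ is diagonal there. The diagonal subgroup of $\cG$ is abelian, $G_K$ acts trivially on it, and $\tau$ acts by inversion. Hence the quotient $\nu$ of $c$ by $c_1$ is anticyclotomic. It is unramified at $Q'$ by (D2). For $q\in Q$, the upper-left entries of $c(t_q)^0$ and $c_1(t_q)^0$ are congruent units with the same square, so $\nu$ is unramified at $q$. This proves (1).

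By (1) and Lemma \ref{lem:nu}, we have $c(\phi)\equiv0\pmod u$. The diagonal entries of $c(\phi)^0$ are even and lie in $uR$, so they lift to $u^2\cP^+$. This gives (2).

Since $\pi\mid\xi$, Proposition \ref{prop:presentation} shows that $R/(\pi,\mu,s^2,u^2)=\Fp[s,u]/(s^2,u^2)$. Over this ring $\cG$ is additive, and on $G_F$ we have
\[c=(\chi+s\alpha)H+u(z+s\dot z)\]
for some class $\dot z\in\HH^1(\Q,V)$. The same formula holds on $D_p$, which acts trivially on $\lie$. By (D2) and (D3), $\dot z$ is unramified outside $Q\cup\{p\}$. At $q\in Q$, the factor of proportionality in (D1) is $\kappa_q+s\alpha(\phi_q)$, and comparing coefficients of $su$ gives \eqref{eq:zdot}. Part (3) follows by evaluating at $\phi$ and $\phi_j$, using Proposition \ref{prop:selmer} and \eqref{eq:ell}.

Finally, $(c_1,0)$ is a point of $\cD(\cO/\xi^2)$ at which $s$, $u$ and $\mu$ vanish. Hence $\beta_j\equiv[\zeta^{p^j}]\pmod{\xi^2}$, which gives (4).
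\end{proof}

\section{Construction of singular components}

In this section, rigid spaces are taken over a finite extension $E$ of $\cO[1/p]$, which we enlarge finitely many times as needed. We write $1+o(1)$ for a function whose difference with $1$ has supremum norm less than $1$. Such a function is a square, because $p$ is odd.

\subsection{The ordinary locus}\label{sec:ordinary}
Introduce a new variable $T$ and substitute $u=sT$. This maps $\cP^+$ into $\cO\lsem s,T^2,\mu\rsem$. Put
\[\theta=(1+aT^2)^{1/2},\qquad\mathbf{v}=\begin{pmatrix}1+\theta\\T\end{pmatrix}.\]
The first matrix of Proposition \ref{prop:shape}(2) sends $\mathbf v$ to $s\theta\,\mathbf v$. If $B$ denotes the second, then $\det(\mathbf v,B\mathbf v)=u\Psi$, where
\[\Psi=b_-(1+\theta)^2-T^2\bigl(b_++2sb_0(1+\theta)\bigr)\in\cO\lsem s,T^2,\mu\rsem.\]
As $1+\theta$ is a unit, both matrices preserve the line spanned by $\mathbf v$ when $\Psi=0$.

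By Proposition \ref{prop:shape}(3), $\Psi$ lies in the maximal ideal, and its partial derivatives with respect to $s$ and to $T^2$ are units. By Weierstrass preparation, the equation $\Psi=0$ has a unique solution $s=\sigma(T,\mu)$ in the maximal ideal of $\cO\lsem T^2,\mu\rsem$, and
\begin{equation}\label{eq:sigma}
\sigma_0(T):=\sigma(T,0)=(T^2-T_0^2)\cdot(\text{a unit of }\cO\lsem T^2\rsem),\qquad T_0^2\in\pi\cO.
\end{equation}

Substituting $s=\sigma$ and $u=\sigma T$ turns $d_j$ into a series $d_j(T,\mu)\in\cO\lsem T^2,\mu\rsem$. Put $h_j(T)=d_j(T,0)$. By Proposition \ref{prop:shape}(3), at $\mu=0$ we have $y_j=\beta_j+\sigma_0A_j$ and $-y_j^+y_j^-=B_j^2$, where $A_j,B_j\in\cO\lsem T^2\rsem$ are congruent to $1$ modulo the maximal ideal. Thus
\begin{equation}\label{eq:factor}
h_j(T)=g_j(T)\,g_j(-T),\qquad g_j=\beta_j+\sigma_0\cdot(A_j+TB_j).
\end{equation}
Put $\delta=|\beta_r|^2$. Since $p^{r+2}-1>12(p^r-1)$, we have
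\begin{equation}\label{eq:sizes}
|\pi|>|\beta_1|>\dots>|\beta_r|>\delta,\qquad|\xi|<\delta^6.
\end{equation}

\subsection{A multiquadratic cover}
Consider the affinoid
\[U=\bigl\{\,|T|\leq|\pi|^{1/4},\ \ |h_j(T)|\geq\delta^4\ \text{ for all }j\,\bigr\},\]
and let $\tilde U\to U$ be the finite \'etale cover defined by $\lambda_j^2=h_j(T)$ for $1\leq j\leq r$. As $h_j$ is even, $\tilde U$ has the involution $\iota(T,\lambda)=(-T,\lambda)$. Let $Y$ be a geometrically connected component of $\tilde U$.

\begin{proposition}\label{prop:cover}
The affinoid $U$ is geometrically connected. The curve $Y$ is stable under $\iota$, and has degree at least $2^{r-1}$ over $U$.
\end{proposition}
\begin{proof}
On the circle $|T|=|\pi|^{1/4}$, formulas \eqref{eq:sigma} and \eqref{eq:factor} give $h_j=C^2T^4(1+o(1))$ for a constant $C\in\cO^\times$. So this circle lies in $U$. Hence $U$ is the nonempty complement of finitely many open discs in a closed disc, and it is geometrically connected. Over the circle, the cover splits into the sheets $\lambda_j=\pm CT^2(1+o(1))$, and each sheet is stable under $\iota$. Since $Y$ surjects onto $U$, it contains one of these sheets. Therefore $\iota(Y)=Y$.

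By \eqref{eq:sizes}, we have $|\beta_j|\neq|T_0|^2$ for at least $r-1$ values of $j$. Fix such a $j$. The series $g_j$ has Weierstrass degree $2$; let $T_j$ be one of its roots in the open unit disc. Then
\[|T_j^2-T_0^2|=|\sigma_0(T_j)|=|\beta_j|,\qquad\text{so}\qquad|\beta_j|\leq|T_j|^2\leq|\pi|.\]
By \eqref{eq:sigma}, we have $|\sigma_0'(T_j)|=|T_j|>|\sigma_0(T_j)|$, and hence $|g_j'(T_j)|=|T_j|$. Moreover, $g_j(-T_j)=-2T_j\sigma_0(T_j)B_j(T_j)$. We obtain
\[|h_j'(T_j)|=|\beta_j|\,|T_j|^2\geq\delta,\qquad|h_i(T_j)|=\max(|\beta_i|,|\beta_j|)^2\geq\delta\quad(i\neq j).\]
The series $h_i$ have integral coefficients. So on the circle $|T-T_j|=\delta^2$,
\[h_j=h_j'(T_j)\,(T-T_j)\,(1+o(1)),\qquad h_i=h_i(T_j)\,(1+o(1))\quad(i\neq j).\]
This circle lies in $U$, and no product of distinct $h_i$ involving $h_j$ is a square on it, even after extending scalars. Thus at least $r-1$ of the functions $h_j$ are geometrically independent modulo squares on $U$. Kummer theory gives the bound on the degree.
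\end{proof}

\subsection{A family of Galois representations}
Let $\cB$ be the affinoid algebra of $Y$, with its supremum norm. It is a domain, and $\|\lambda_j^{-1}\|\leq\delta^{-2}$. We solve the equations of Proposition \ref{prop:presentation} in $\cB$. Consider the map
\[\mu\longmapsto\left(\frac{\xi}{\lambda_j}\Bigl(1+\frac{d_j(T,\mu)-h_j(T)}{\lambda_j^2}\Bigr)^{-1/2}\right)_{1\leq j\leq r}\]
on the closed ball of radius $|\xi|\delta^{-2}<\delta^4$ in $\cB^r$. It is well defined, it preserves this ball, and its Lipschitz constant is at most $|\xi|\delta^{-6}<1$. So it has a unique fixed point $\mu$, which satisfies
\begin{equation}\label{eq:mu}
\mu_j^2\,d_j(T,\mu)=\xi^2,\qquad\mu_j=\xi\lambda_j^{-1}(1+o(1)),\qquad\|\mu_j\|<\delta^4.
\end{equation}
With $s=\sigma(T,\mu)$ and $u=sT$, Proposition \ref{prop:presentation} gives a continuous map $R\to\cB$, and hence a representation
\[\rho=(1+\pi c)\rho_0\colon G_\Q\to\GL_2(\cB).\]
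By uniqueness of the fixed point, $\iota$ fixes $\mu$. It therefore fixes $s$ and $\theta$, and sends $u$ to $-u$.

By \S\ref{sec:ordinary}, the group $D_p$ acts on the direct summand $\cB\mathbf v$ through a character $\eta$, and on the quotient through $\eta^{-1}$. We have
\[\eta(\gamma)=(1+\pi^2s^2\theta^2)^{1/2}+\pi s\theta.\]
Let $\tilde\eta$ be the character of $G_\Q$ which factors through the cyclotomic $\Zp$-extension and satisfies $\tilde\eta(\gamma)=\eta(\gamma)$. Then $\tilde\eta$ and $\eta$ agree on $I_p$. Put
\[\rho_Y=\rho\otimes\tilde\eta,\qquad w=\eta(\gamma)^2-1=2\pi s\theta\,\eta(\gamma).\]
Under $\rho_Y$, the line $\cB\mathbf v$ is $D_p$-stable with unramified quotient $\tilde\eta\eta^{-1}$, and $\det\rho_Y=\tilde\eta^2\det\rho_0$. Note that $w$ and $s$ generate the same ideal of $\cB$.

For $\omega\in\{\pm1\}^r$, consider the finite order character
\[\psi_\omega=\psi_0\cdot\zeta^{\chi}\cdot\prod_{j=1}^r\zeta_p^{\omega_j\chi_j}.\]
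The representations $\Ind\psi_\omega$ are odd, absolutely irreducible and trivial on $D_p$. They are pairwise non-isomorphic, because the $\psi_\omega$ are distinct lifts of $\bar\psi$ and $\bar\psi\neq\bar\psi^\tau$.

\begin{proposition}\label{prop:zeros}
The function $s$ is not identically zero on $Y$. For at least $2^{r-1}$ values of $\omega$, it has a zero $P_\omega\in Y$ such that
\[\rho_Y\equiv\iota^*\rho_Y\equiv\Ind\psi_\omega\pmod{s\,\widehat{\cO}_{Y,P_\omega}}\]
as matrix-valued functions on $G_\Q$.
\end{proposition}
\begin{proof}
Let $U_0$ be the connected component of $\{|T^2-T_0^2|\leq\delta\}$ containing $T_0$. It is a closed disc, on which $\sigma_0$ has supremum norm $\delta$. By \eqref{eq:factor} and \eqref{eq:sizes}, we have $h_j=\beta_j^2(1+o(1))$ on $U_0$. So $U_0\subseteq U$, and the cover splits over $U_0$ into sheets $U_\omega$, on which $\lambda_j=\omega_j\beta_j(1+o(1))$. By Proposition \ref{prop:cover}, at least $2^{r-1}$ of these sheets lie in $Y$.

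On such a sheet, $\|s-\sigma_0\|<\delta^4$ by \eqref{eq:mu}. Thus $s$ has norm $\delta$ on $U_\omega$, but smaller absolute value at $T=T_0$. A nowhere vanishing function on a closed disc has constant absolute value, so $s$ has a zero $P_\omega\in U_\omega$.

Modulo $s$, we have $u=0$ and $\tilde\eta=1$, and in particular $\iota^*\rho_Y\equiv\rho_Y\equiv\rho$. By Proposition \ref{prop:shape}(1), we have $c=c_1*\nu$ on $G_K$, and $\nu(\gamma)$ is trivial. By Lemma \ref{lem:nu}, $\nu$ is determined by the matrices $\rho(t_j)$, which are diagonal of order dividing $p$. The $p$-th roots of unity in the local $E$-algebra $\widehat{\cO}_{Y,P_\omega}/(s)$ are constants, so it remains to evaluate $\rho(t_j)$ at $P_\omega$. There we have $c(t_j)^0=\mu_jy_jH$ with $|y_j-\beta_j|<\delta^4$. By \eqref{eq:mu}, $\mu_jy_j$ has square $\xi^2$ and equals $\omega_j\xi(1+o(1))$. Hence $\mu_jy_j=\omega_j\xi$, that is, $\rho(t_j)=\diag(\zeta_p^{\omega_j},\zeta_p^{-\omega_j})$.
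\end{proof}

\subsection{Modularity}
We use the following case of the Fontaine--Mazur conjecture, due to Kisin, Emerton, Pa\v{s}k\=unas and Hu--Tan; see \cite{Kis,HT} and \cite[Theorem 1.0.4]{Pan}.

\begin{theorem}\label{thm:FM}
Let $p\geq5$, and let $\varrho\colon G_\Q\to\GL_2(\overline{\Q}_p)$ be continuous, odd, unramified almost everywhere, and potentially semistable at $p$ with distinct Hodge--Tate weights. Assume that its reduction is absolutely irreducible on $G_{\Q(\mu_p)}$. Then $\varrho$ is a Tate twist of the representation attached to a newform.
\end{theorem}

The condition on the reduction holds for $\bar\rho$, which is absolutely irreducible and unramified at $p$.

For every prime $q\neq p$, the group $\rho_Y(I_q)$ is finite, by (D1)--(D3) and Lemma \ref{lem:order}. The trace of $\rho_Y$ on this group is constant on $Y$, because $Y$ is geometrically connected. Hence all specializations of $\rho_Y$ have the same prime-to-$p$ Artin conductor, which we call $N$.

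We normalize the weight variable so that $X$ acts by $(1+p)^{k-1}-1$ on forms of weight $k$ and level $Np$. As a $\Lambda$-algebra, $\T(N)$ is generated by the operators $T_q$ for $q\nmid Np$, the operators $U_q$ for $q\mid Np$, and the diamond operators indexed by $(\Z/Np\Z)^\times$.

\begin{proposition}\label{prop:modular}
There is a morphism $f\colon Y\to\cC^\ord(N)_E$ under which $X$ pulls back to $w$, the diamond operators pull back to constants, and for every prime $q$ the operator $T_q$ or $U_q$ pulls back to the trace of Frobenius on
\begin{itemize}
\item the $I_q$-coinvariants of $\rho_Y$, if $q\neq p$;
\item the quotient $\cB^2/\cB\mathbf v$, if $q=p$.
\end{itemize}
\end{proposition}
\begin{proof}
On a disc $U_\omega\subseteq Y$, the function $w$ is nonconstant and has a zero, so it takes all sufficiently small values. Hence there are infinitely many points $y\in Y$ with $w(y)=(1+p)^{k-1}-1$ for some integer $k\geq3$ congruent to $1$ modulo $p-1$. At such a point, $\rho_Y|_{D_p}$ is an extension of an unramified character by an unramified twist of $\chi_\cyc^{k-1}$. It is crystalline, because $k\geq3$.

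By Theorem \ref{thm:FM} and local-global compatibility \cite{Car,Sai}, the specialization of $\rho_Y$ at $y$ is attached to a $p$-ordinary newform of weight $k$, level $N$ and nebentype $\det\rho_0$. The eigenvalues of its ordinary $p$-stabilization are the values at $y$ of the functions in the statement. So every polynomial relation over $\Lambda$ between the generators of $\T(N)$ is satisfied by these functions at infinitely many points of the connected smooth affinoid curve $Y$, and therefore holds in $\cB$. We obtain a homomorphism of $\Lambda$-algebras $\T(N)\to\cB$. It is continuous, as $\T(N)$ is finite over $\Lambda$ and $\|w\|<1$, and it defines $f$.
\end{proof}

\subsection{The singular points}
Enlarge $E$ so that the points $P_\omega$ are rational and all irreducible components of $\cC^\ord(N)_E$ are geometrically irreducible \cite{Con}. Since $Y$ is irreducible, $f$ maps it into one such component $Z$. Theorem \ref{thm:intro} follows from the next result, on taking $2^{r-1}\geq n$.

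\begin{theorem}\label{thm:main}
The component $Z$ has residual representation $\bar\rho$ and no complex multiplication. The points $x_\omega=f(P_\omega)$, of which there are at least $2^{r-1}$, are distinct, and each of them has properties \textup{(1)--(3)} of Theorem \ref{thm:intro}.
\end{theorem}
\begin{proof}
The Galois pseudocharacter of $Z$ pulls back to $\tr\rho_Y$, so the residual representation is $\bar\rho$. Any nontrivial self-twist of $\bar\rho$ occurs in $\lie=\Fp(\varepsilon_K)\oplus V$, so $Z$ could only have complex multiplication by $K$. This is excluded, because $\phi\tau\notin G_K$ and
\[\tr\rho(\phi\tau)=\pi sT\,(b_++b_-)\neq0.\]

By Proposition \ref{prop:zeros}, the point $x_\omega$ has Galois representation $\Ind\psi_\omega$ and $U_p$-eigenvalue $1$. It is therefore the $p$-stabilization of the theta series of $\psi_\omega$, a newform of weight $1$ and level $N$ whose Hecke polynomial at $p$ has the double root $1$. This proves (1), and shows that the $x_\omega$ are distinct.

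Fix $\omega$, and write $x=x_\omega$ and $P=P_\omega$. Put $A=\widehat{\cO}_{Z,x}$, and let $A'=\widehat{\cO}_{Y,P}$, a discrete valuation ring. As $\Ind\psi_\omega$ is absolutely irreducible, the pseudocharacter over $A$ is the trace of a representation $\rho_A\colon G_\Q\to\GL_2(A)$ lifting $\Ind\psi_\omega$, and lifts of $\Ind\psi_\omega$ to complete local rings are determined up to conjugacy by their traces \cite{Nys,Rou}.

By Propositions \ref{prop:zeros} and \ref{prop:modular}, the pullbacks to $A'$ of any element of $\T(N)$ under $f$ and under $f\circ\iota$ are both congruent modulo $s$ to its value at $x$. So these two morphisms induce homomorphisms
\[f_+,f_-\colon A\to A',\qquad f_\pm(\gm_A)\subseteq sA'.\]
Put $\rho_+=\rho_Y$ and $\rho_-=\iota^*\rho_Y$, viewed over $A'$. There are $M_\pm\in\GL_2(A')$ such that $\rho_\pm=M_\pm\,f_\pm(\rho_A)\,M_\pm^{-1}$. Both $\rho_\pm$ and $f_\pm(\rho_A)$ reduce to $\Ind\psi_\omega$ modulo $s$. Hence $M_\pm$ is scalar modulo $s$.

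Suppose that $\rho_A$ has an ordinary filtration $\Fil$. The span of $M_\pm f_\pm(\Fil)$ is an ordinary filtration of $\rho_\pm$. Such a filtration is unique, since it must be the saturation of the image of $\rho_\pm(\gamma)-1$, a matrix which is nonzero because $w\neq0$. So it is the line through $(1+\theta,\pm T)$. Modulo $s$, both of these lines are equal to the constant line obtained by reducing $\Fil$ modulo $\gm_A$. It follows that $T\in sA'$.

In particular, $T(P)=0$. Then $P$ is fixed by $\iota$, and $T$ is a uniformizer of $A'$, because $Y$ is \'etale over $U$. But $s$ is $\iota$-invariant and vanishes at $P$, so $s\in T^2A'$. This contradicts $T\in sA'$, and proves (2).

Finally, suppose that $Z$ is smooth at $x$. Then $A$ is a discrete valuation ring, and $f_+$ is injective, since $X\in\gm_A$ and $f_+(X)=w\neq0$. The saturation of the image of $\rho_A(\gamma)-1$ is then an ordinary filtration of $\rho_A$, as one checks after the faithfully flat base change $f_+$. This contradicts (2), and proves (3).
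\end{proof}

\begin{remark}
We have $\iota^*\rho_Y=H(\rho_Y\otimes\varepsilon_K)H$, so $Z$ carries both the family $\rho_Y$ and its twist by $\varepsilon_K$. If $T(P_\omega)\neq0$, then $P_\omega$ and $\iota(P_\omega)$ give two distinct branches of $Z$ through $x_\omega$, with different residual ordinary lines. The proof above does not need to know whether this is the case. By \cite[Theorem B]{BD1}, the singularity is an ordinary double point when two anticyclotomic $\mathcal{L}$-invariants attached to $\psi_\omega$ are nonzero, as predicted by the strong four exponentials conjecture.
\end{remark}

\begin{thebibliography}{BMP25}

\bibitem[BeDi16]{BeDi}
J.~Bella\"iche and M.~Dimitrov, \emph{On the eigencurve at classical weight $1$ points}, Duke Math. J. \textbf{165} (2016), 245--266.

\bibitem[BD21a]{BD1}
A.~Betina and M.~Dimitrov, \emph{Geometry of the eigencurve at CM points and trivial zeros of Katz $p$-adic $L$-functions}, Adv. Math. \textbf{384} (2021), 107724.

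\bibitem[BD21b]{BD2}
A.~Betina and M.~Dimitrov, \emph{A geometric view on Iwasawa theory}, J. Th\'eor. Nombres Bordeaux \textbf{33} (2021), 703--731.

\bibitem[BMP25]{BMP}
A.~Betina, A.~Maksoud and A.~Pozzi, \emph{The eigencurve at crystalline points with scalar Frobenius and Gross--Stark regulators}, arXiv:2502.00876.

\bibitem[B\"oc99]{Boc}
G.~B\"ockle, \emph{A local-to-global principle for deformations of Galois representations}, J. Reine Angew. Math. \textbf{509} (1999), 199--236.

\bibitem[Buz07]{Buz}
K.~Buzzard, \emph{Eigenvarieties}, $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. \textbf{320}, 2007, 59--120.

\bibitem[Car86]{Car}
H.~Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{19} (1986), 409--468.

\bibitem[CM98]{CM}
R.~Coleman and B.~Mazur, \emph{The eigencurve}, Galois representations in arithmetic algebraic geometry, London Math. Soc. Lecture Note Ser. \textbf{254}, 1998, 1--113.

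\bibitem[Con99]{Con}
B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier \textbf{49} (1999), 473--541.

\bibitem[DG12]{DG}
M.~Dimitrov and E.~Ghate, \emph{On classical weight one forms in Hida families}, J. Th\'eor. Nombres Bordeaux \textbf{24} (2012), 669--690.

\bibitem[FKP21]{FKP}
N.~Fakhruddin, C.~Khare and S.~Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. \textbf{170} (2021), 3505--3599.

\bibitem[GV04]{GV}
E.~Ghate and V.~Vatsal, \emph{On the local behaviour of ordinary $\Lambda$-adic representations}, Ann. Inst. Fourier \textbf{54} (2004), 2143--2162.

\bibitem[HR08]{HR}
S.~Hamblen and R.~Ramakrishna, \emph{Deformations of certain reducible Galois representations, II}, Amer. J. Math. \textbf{130} (2008), 913--944.

\bibitem[Hid86]{Hida}
H.~Hida, \emph{Galois representations into $\mathrm{GL}_2(\mathbb{Z}_p[[X]])$ attached to ordinary cusp forms}, Invent. Math. \textbf{85} (1986), 545--613.

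\bibitem[HT15]{HT}
Y.~Hu and F.~Tan, \emph{The Breuil--M\'ezard conjecture for non-scalar split residual representations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 1383--1421.

\bibitem[KLR05]{KLR}
C.~Khare, M.~Larsen and R.~Ramakrishna, \emph{Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. \textbf{127} (2005), 709--734.

\bibitem[Kis09]{Kis}
M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\mathrm{GL}_2$}, J. Amer. Math. Soc. \textbf{22} (2009), 641--690.

\bibitem[MR04]{MR}
B.~Mazur and K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. \textbf{168} (2004), no.~799.

\bibitem[Nys96]{Nys}
L.~Nyssen, \emph{Pseudo-repr\'esentations}, Math. Ann. \textbf{306} (1996), 257--283.

\bibitem[Pan22]{Pan}
L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022), 1031--1169.

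\bibitem[Ram02]{Ram}
R.~Ramakrishna, \emph{Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. \textbf{156} (2002), 115--154.

\bibitem[Rou96]{Rou}
R.~Rouquier, \emph{Caract\'erisation des caract\`eres et pseudo-caract\`eres}, J. Algebra \textbf{180} (1996), 571--586.

\bibitem[Sai97]{Sai}
T.~Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. \textbf{129} (1997), 607--620.

\bibitem[Stu23]{Stu}
E.~Stubley, \emph{Classical forms of weight one in ordinary families}, J. Th\'eor. Nombres Bordeaux \textbf{35} (2023), 167--217.

\bibitem[Tay08]{Tay}
R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{108} (2008), 183--239.

\end{thebibliography}

\end{document}
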